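\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Geodesic Zeta Functions and Prime Geodesics for Hyperbolic Buildings: A Hecke Algebra Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact quotient of a thick regular hyperbolic building of any dimension. We show that the Euler product over the closed geodesics of $M$ is a finite alternating product of Fredholm determinants with coefficients in the Hecke algebra. It therefore extends meromorphically to $\C$.

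We also show that, apart from a simple pole at the entropy, it has no zero or pole in a strip to the left of its line of convergence. The width of the strip is bounded below by a multiple of the spectral gap of the chamber graph. This gives a prime geodesic theorem with a power saving, whose exponent is uniform in expanding families.
\end{abstract}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
Closed geodesics in a building, or in a compact quotient of one, can be counted with Hecke operators. For Euclidean buildings this leads to the zeta functions of Ihara and Hashimoto \cite{Ih,Ha} in dimension one, and to those of Kang--Li and Kang--Yu \cite{KL,KY} in higher dimension. For spherical buildings, Shen \cite{Sh} writes the geodesic flow on edges as a product of double coset operators, each passing from a face to its opposites in a link, and deduces that the eigenvalues are roots of powers of $q$. In both geometries the geodesics under study are the walks of a finite graph, and the zeta function is rational.

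Hyperbolic buildings form the third geometry. Their closed geodesics have incommensurable lengths, so the model to follow is Selberg's zeta function. For negatively curved manifolds, meromorphic continuation is due to Selberg, Ruelle, Fried and Giulietti--Liverani--Pollicott \cite{Se,Ru,Fr,GLP}. Power savings in variable curvature rest on Dolgopyat's method \cite{Do,PS}. These results concern smooth flows, whereas geodesics in a thick building branch at every wall.

For compact quotients of general CAT$(-1)$ spaces, Roblin \cite{Ro} proved the prime geodesic theorem without an error term, and Constantine--Lafont--Thompson \cite{CLT} constructed a H\"older symbolic coding. Error terms for simplicial trees are treated in \cite{BPP}. A pole--free strip is false in this generality: the zeta function of a metric graph is almost periodic, and has infinitely many poles in every strip along its line of convergence. To our knowledge, neither continuation to $\C$ nor a power saving was known for any thick hyperbolic building.

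Our main theorem~\ref{main} proves both in all dimensions. The starting point is the link--by--link description of geodesics in \cite{Sh}. Applied to the spherical links of a hyperbolic building, it turns the count into a sum of Hecke traces over billiard trajectories in one polytope. M\"obius inversion in the weak order then replaces trajectories by words, and counts each geodesic exactly once, including those that run inside walls. The result is an Ihara--type determinant formula (Theorem~\ref{det}).

Several ideas are borrowed. Determinants of Hecke--valued Poincar\'e series were studied in the affine case by Kang--McCallum \cite{KM}. Lemma~\ref{euler} adapts an argument of Bestvina \cite{Be}. The exterior powers in Section~\ref{s3} go back to Manning \cite{Ma} and Ruelle \cite{Ru}. The oscillation estimate follows Dolgopyat \cite{Do}, in the form developed by Naud and Stoyanov \cite{Na,St}.

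\paragraph{Organization of the paper}
\begin{itemize}
\item Section~\ref{s1} introduces the building and its zeta function, and states the main theorem.
\item Section~\ref{s2} rewrites the zeta function as a signed sum of Hecke traces over words.
\item Section~\ref{s3} constructs the transfer operators and proves the determinant formula.
\item Section~\ref{s4} establishes the zero--free strip and completes the proof.
\item Section~\ref{s5} works out right--angled polygons and simplices.
\end{itemize}

\section{Settings and Main Theorem}\label{s1}

\paragraph{The Coxeter group}
Let $P\subset\HH^n$, $n\ge2$, be a compact Coxeter polytope, and let $(W,S)$ be the Coxeter system generated by the reflections in its facets. A \emph{wall} is the fixed hyperplane of a reflection of $W$; the wall of $s\in S$ is $H_s$. A subset $J\subseteq S$ is \emph{spherical} if $W_J=\langle J\rangle$ is finite. It then determines a face $P_J$ of codimension $|J|$, and $w_J$ denotes the longest element of $W_J$. Fix $o$ in the interior of $P$ and put $d(w)=d(o,wo)$.

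\paragraph{Hyperbolic buildings}
Let $X$ be a building of type $(W,S)$ in which each $s$--panel lies in $q_s+1$ chambers, with $2\le q_s<\infty$. Realizing each chamber as a copy of $P$ makes $X$ a CAT$(-1)$ space with apartments $\HH^n$ \cite{GP}. Let $\Gamma$ be a group of type--preserving automorphisms acting freely and cocompactly on $X$, and put $M=\Gamma\backslash X$.

\paragraph{Hecke operators}
Let $E$ be the Hilbert space of functions on the chambers of $M$. With $\delta$ the Weyl distance of $X$, set
\[
(T_wf)(c)=\sum_{\delta(c,c')=w}f(c').
\]
The sum has $q_w=q_{s_1}\cdots q_{s_m}$ terms, where $s_1\cdots s_m$ is a reduced word for $w$. We have $T_uT_v=T_{uv}$ when lengths add. Each $T_s$ is self--adjoint with eigenvalues $q_s$ and $-1$, and $e_s=(1+T_s)/(1+q_s)$ is a projection. For spherical $J$, let $E_J$ be the subspace fixed by all $e_s$, $s\in J$. It is the space of functions on the faces of $M$ of type $J$. Let $E^\circ$ be the orthogonal complement of the constants. The \emph{spectral gap} of $M$ is
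\[
\varepsilon(M)=\min\Bigl\{\sum_{s\in S}\|f-e_sf\|^2: f\in E^\circ,\ \|f\|=1\Bigr\}\in(0,|S|].
\]

\paragraph{Geodesics and the zeta function}
Let $h$ be the abscissa of convergence of $\sum_wq_we^{-zd(w)}$. It is the volume entropy of $X$ (see \cite{LL}) and the critical exponent of $\Gamma$. The \emph{geodesic zeta function} is
\[
\zeta_M(z)=\prod_\gamma\bigl(1-e^{-z\ell(\gamma)}\bigr)^{-1},
\]
where $\gamma$ runs over all oriented primitive closed geodesics of $M$ and $\ell(\gamma)$ is the length. Let $\pi_M(t)$ be the number of $\gamma$ with $\ell(\gamma)\le t$. It has exponential growth rate $h$ \cite{CK}.

\begin{thm}\label{main}
There are $c,c'>0$, depending only on $P$ and $(q_s)$, such that the following hold for every $M$.
\begin{enumerate}
\item $\zeta_M$ is a quotient of entire functions of order at most $n+1$.
\item In the half--plane $\re z>h-c\,\varepsilon(M)$, the function $\zeta_M$ has a simple pole at $h$, no other pole, and no zero.
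\item $\pi_M(t)=\li(e^{ht})+O_M\bigl(e^{(h-c'\varepsilon(M))t}\bigr)$.
\end{enumerate}
\end{thm}

\paragraph{Notation and conventions.}
We write $|w|$ for word length, $\ell(w)$ for translation length in $\HH^n$, and $u\le v$ when $|v|=|u|+|u^{-1}v|$ (the weak order). The simple roots are $\Delta=\{\alpha_s\}$, and $\Delta_J=\{\alpha_s:s\in J\}$. For standard facts on Coxeter groups see \cite{BB}. The letters $c,C$ denote positive constants that may change.

We have $d(w)\asymp|w|$. By the Morse lemma, a minimal gallery stays at bounded distance from the geodesic joining its ends. Hence
\begin{equation}\label{morse}
d(uv)\ge d(u)+d(v)-C\qquad\text{whenever }|uv|=|u|+|v|.
\end{equation}

\section{From the Zeta Function to a Hecke Algebra Problem}\label{s2}
We first count the closed geodesics lying over a given line of $\HH^n$. We then replace the sum over lines by a sum over words, which finite automata can handle.

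\subsection{Ribbons}
A \emph{ribbon} is a pair $(J,u)$ with $J$ spherical and $u^{-1}\Delta_J\subseteq\Delta$ (cf.\ \cite{BH2}). Write $u^{-1}\Delta_J=\Delta_{J^u}$. For $s\in J$ we have $T_sT_u=T_{su}=T_uT_{u^{-1}su}$. So $T_u$ maps $E_{K^u}$ bijectively onto $E_K$ for every $K\subseteq J$.

The basic ribbons are given by
\[
u(J,K)=w_Jw_K,\qquad J\subseteq K\text{ spherical}.
\]
For $u=u(J,K)$, the operator $T_u:E_{J^u}\to E_J$ sums over the faces opposite to a given face of type $J$, in the link of its face of type $K$. These are the double coset operators of \cite{Sh}.

\begin{lemma}\label{descent}
If $(J,v)$ is a ribbon and $v\ne1$, then $\sum(-1)^{|K\setminus J|}=0$, the sum being over spherical $K\supseteq J$ with $u(J,K)\le v$.
\end{lemma}
\begin{proof}
The set $Y$ of left descents of $v$ is nonempty and disjoint from $J$. Since $w_Jv=vw_{J^v}$ with lengths adding, every element of $J\cup Y$ is a left descent of $w_Jv$. So if $K\setminus J\subseteq Y$, then $K$ is spherical and $w_K\le w_Jv$, which gives $u(J,K)\le v$. Conversely, the left descent set of $u(J,K)$ is $K\setminus J$. The sum therefore runs over the subsets of $Y$.
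\end{proof}

To treat geodesics inside walls we use graded coefficients. For a finite set $Y$ let $\det Y$ be the top exterior power of $\C^Y$, and put
\[
E_J^j=\bigoplus_{K\subseteq J,\ |J\setminus K|=j}E_K\otimes\det(J\setminus K).
\]
A ribbon gives isomorphisms $T_{J,u}:E^j_{J^u}\to E^j_J$, acting by $T_u$ on the first factor and by relabelling on the second. They are multiplicative when lengths add. If $J^u=J$, set $\str T_{J,u}=\sum_j(-1)^j\tr(T_{J,u}\mid E_J^j)$.

\subsection{Closed geodesics as traces}
Let $L\subset\HH^n$ be the oriented axis of an element of $W$ of infinite order. The walls containing $L$ generate its finite pointwise stabilizer $W_L$, and cut $\HH^n$ into \emph{sectors}. No other wall contains an endpoint of $L$, since its translates along $L$ would accumulate.

From each $W$--orbit of such lines choose one $L$ having a point $y\in P$ with stabilizer $W_L$. Then $W_L=W_I$ for some spherical $I=I(L)$. The elements of $W$ that preserve the oriented line $L$ and the sector containing $P$ form an infinite cyclic group. Let $g_L$ be its generator that translates forward. It permutes $\Delta_I$.

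\begin{prop}\label{lines}
For large $\re z$,
\[
\log\zeta_M(z)=\sum_L\sum_{k\ge1}\frac1k\tr\bigl(T_{g_L^k}\mid E_{I(L)}\bigr)\,e^{-zk\ell(g_L)}.
\]
\end{prop}
\begin{proof}
Follow $L$ from $y$ to $g_L^ky$, recording the face $xP_J$ in which it runs, with $xP$ in the chosen sector. When $L$ meets a smaller face $xP_K$, the pair $(x,J)$ changes to $(xu,J^u)$ with $u=u(J,K)$. The product of these elements $u$ is $g_L^k$. Their lengths add, because $L$ crosses each wall at most once.

The link of a point of $X$ inside a face of type $K$ is the join of a sphere and a spherical building of type $K$. A geodesic arriving through a face of type $J$ therefore has exactly one continuation in each opposite face, and no others. Under the type map $X\to P=W\backslash\HH^n$ all continuations have the same image. Thus each closed geodesic of $M$ lies over a unique chosen line $L$. Moreover $\tr(T_{g_L^k}\mid E_I)$ counts the closed geodesics of length $k\ell(g_L)$ over $L$, with a base point over the tangent vector of $L$ at $y$.

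A primitive geodesic of length $j\ell(g_L)$ has $j$ such base points. Its contribution to the right side is $\sum_m\frac{j}{jm}e^{-zjm\ell(g_L)}$, which is the logarithm of its Euler factor.
\end{proof}

\subsection{M\"obius inversion and straight words}
A \emph{move} is a pair $J\subsetneq K$ of spherical sets. It leads from $J$ to $J^u$, where $u=u(J,K)$, and has sign $(-1)^{|K\setminus J|-1}$. A \emph{closed word} is a sequence of $m\ge1$ consecutive moves returning to its initial set $J$. Let $u_1,\dots,u_m$ be its elements and $g=u_1\cdots u_m$. The word is \emph{straight} if $|g^r|=r\sum_i|u_i|$ for all $r\ge1$. Its sign is the product of the signs of its moves.

\begin{prop}\label{words}
For large $\re z$,
\[
\log\zeta_M(z)=\sum_{m\ge1}\frac1m\sum_{\substack{\text{straight words}\\\text{of $m$ moves}}}(\mathrm{sign})\,\str(T_{J,g})\,e^{-z\ell(g)}.
\]
\end{prop}

The series converges absolutely for large $\re z$, since $\ell(g)\ge cm$. A geodesic is shadowed by many straight words, and the next lemma shows that their signs add up correctly.

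\begin{lemma}\label{euler}
Let $Q$ be a poset with finite intervals, binary joins and M\"obius function $\mu$. Let $g$ be an automorphism of $Q$ with finitely many orbits. Suppose that $a<ga$ for some $a$, and that for all $x,x'$ one has $g^{-r}x'\le x$ for large $r$. Then
\[
\sum_{x\in Q/\langle g\rangle}\ \sum_{m\ge1}\frac1m\sum_{x=x_0<\dots<x_m=gx}\ \prod_{i=1}^m\bigl(-\mu(x_{i-1},x_i)\bigr)=1.
\]
\end{lemma}
\begin{proof}
The inner double sum is the value at $(x,gx)$ of $-\log\mu=\log(\mu^{-1})$ in the incidence algebra. So we may replace the product by $(-1)^{m-1}$. The total becomes $\sum(-1)^{m-1}$ over the nonempty $g$--invariant chains, where $m$ is the number of orbits in the chain.

Group these chains by their largest element $b$ with $ga\not\le b$. The elements of the chain in $(g^{-1}b,b]$ are then $\ge a$. The chains with a given $b$ thus correspond to the chains, possibly empty, in
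\[
\{x: a\vee g^{-1}b\le x<b\}.
\]
If this poset is nonempty it has a minimum, and the signed count is $0$. It is empty exactly when $b=a\vee g^{-1}b$. Iterating this equation gives $b=a\vee g^{-r}b=a$ for large $r$. So only $b=a$ contributes, and it contributes $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{words}]
\textbf{Step 1: The posets.} Fix a chosen line $L$, and put $I=I(L)$ and $g=g_L^k$. Let $Q$ be the set of $x\in W$ such that every wall separating $P$ from $xP$ is crossed transversally by $L$. Write $x\preceq x'$ if every wall separating $xP$ from $x'P$ is crossed by $L$ from the side of $xP$ to the side of $x'P$. The group $\langle g_L\rangle$ acts on $Q$, and $1\prec g$. Left multiplication by $x^{-1}$ identifies an interval $[x,x']$ with the weak order interval $[1,x^{-1}x']$. Since $Q$ is the increasing union of the intervals $[g^{-r},g^r]$, it is a lattice. By the Morse lemma it lies at bounded distance from $L$, so $Q/\langle g\rangle$ is finite.

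For a $g$--stable subset $J\subseteq I$, let
\[
Q_J=\{x\in Q:x^{-1}\Delta_J\subseteq\Delta\},\qquad x^{-1}\Delta_J=\Delta_{J^x}.
\]
This set contains $\langle g\rangle$, and we claim that it is closed under joins. After translating by a power of $g$ we may take $x,x'\succeq1$ in $Q_J$. For $s\in J$, the root $x^{-1}\alpha_s$ is simple exactly when $x\le sx$. Left multiplication by $s$ is an order isomorphism from $\{v:v\not\ge s\}$ onto $\{v:v\ge s\}$. Hence $x\vee x'\le sx\vee sx'=s(x\vee x')$, proving the claim.

By Lemma~\ref{descent}, the M\"obius function of $Q_J$ is $\mu(x,x')=(-1)^{|K\setminus J^x|}$ if $x^{-1}x'=u(J^x,K)$, and $0$ otherwise.

\textbf{Step 2: Words as chains.} Repeating a straight word with product $g$ gives a bi--infinite minimal gallery whose ends are those of the axis of $g$. The gallery crosses each wall at most once. So it crosses no wall disjoint from the axis. It also crosses no wall containing the axis, because $g$ permutes these finitely many walls. The walls indexed by the initial set of the word are permuted by $g$. Hence they contain the axis and bound the sector of the gallery.

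Translate so that the axis is a chosen line $L$ and the sector contains $P$. This translation is unique up to $\langle g_L\rangle$. The word becomes an integer $k$, a $g_L^k$--stable set $J\subseteq I$, and a chain $x_0\prec\dots\prec x_m=g_L^kx_0$ in $Q_J$ with all $\mu(x_{i-1},x_i)\neq0$. Conversely, each such chain gives a straight word, whose sign is $\prod_i(-\mu(x_{i-1},x_i))$.

\textbf{Step 3: The traces.} For $x\preceq x'$ in $Q_J$ put $T(x,x')=T_{J^x,x^{-1}x'}$. If also $x\prec gx$ and $x'\prec gx'$, then
\[
T(x,gx)\,T(x,x')=T(x,gx')=T(x,x')\,T(x',gx').
\]
The set $\{x\in Q_J:x\prec gx\}$ contains $1$ and is closed under joins. So all $T(x,gx)$ are conjugate to $T_{J,g}$. By Lemma~\ref{euler}, the words attached to $(L,k)$ contribute
\[
\frac1k\,e^{-z\ell(g)}\sum_{J\subseteq I,\ J^g=J}\str T_{J,g}.
\]
The factor $1/k$ comes from dividing by $\langle g_L\rangle$ instead of $\langle g\rangle$. Finally,
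\[
\str T_{J,g}=\sum_{K\subseteq J,\ K^g=K}(-1)^{\#(J\setminus K)/\langle g\rangle}\tr(T_g\mid E_K).
\]
Summing over $J$ cancels every term except $K=I$. Proposition~\ref{lines} now applies.
\end{proof}

\section{Transfer Operators and the Determinant Formula}\label{s3}
In this section we realize the three remaining ingredients of Proposition~\ref{words} as traces. Signs come from an alternating sum of operators, straightness from an automaton, and $e^{-z\ell(g)}$ from holomorphic forms.

\subsection{Small walls and contracting domains}
A wall is \emph{small} if no wall separates it from the interior of $P$. For $v\in W$, let $N(v)$ be the set of small walls separating $P$ from $v^{-1}P$. We use two theorems of Brink and Howlett \cite{BH1}, \cite[\S\S4.7--4.8]{BB}.
\begin{itemize}
\item There are finitely many small walls. One has $|vs|>|v|$ exactly when $H_s\notin N(v)$, and in that case
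\begin{equation}\label{trans}
N(vs)=\{H_s\}\cup\{sH:H\in N(v),\ sH\text{ small}\}.
\end{equation}
\item The lexicographically first reduced words of the elements of $W$, which we call \emph{normal words}, form a regular language.
\end{itemize}
We call the sets $N(v)$ \emph{states}. An element $u$ is \emph{admissible} at $\sigma=N(v)$ if $|vu|=|v|+|u|$, and we then put $\sigma u=N(vu)$. By \eqref{trans}, both notions depend only on $\sigma$.

Use the hyperboloid model with form $\langle\ ,\ \rangle$ and $o=(1,0,\dots,0)$. Let $W$ act projectively on the points $\hat x=(1,x)$, $x\in\C^n$. The real unit ball is then the Klein model. Put $\lambda_u(x)=-\langle\hat x,uo\rangle$, so that
\[
u^{-1}\hat x=\lambda_u(x)\,\widehat{u^{-1}x},\qquad\lambda_{uv}(x)=\lambda_u(x)\lambda_v(u^{-1}x).
\]
Let $C_\sigma$ be the closure in the Klein model of $\{v^{-1}o:N(v)=\sigma\}$.

\begin{lemma}\label{domains}
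There are bounded open sets $\Omega_\sigma\supset C_\sigma$ in $\C^n$, each with finitely many components, such that for $u\ne1$ admissible at $\sigma$ and $x,x'\in\Omega_\sigma$:
\begin{enumerate}
\item $u^{-1}\Omega_\sigma$ lies in a compact subset of $\Omega_{\sigma u}$ that is independent of $u$;
\item $\re\lambda_u(x)>0$, and the principal logarithm $\tau_u=\log\lambda_u$ is an additive cocycle with $\tau_u(x)=d(u)+O(1)$;
\item $|u^{-1}x-u^{-1}x'|\le Ce^{-d(u)}|x-x'|$.
\end{enumerate}
\end{lemma}
\begin{proof}
At $x=v^{-1}o$ we have $\lambda_u(x)=\cosh d(vu)/\cosh d(v)\asymp e^{d(u)}$ by \eqref{morse}. The gradient of $\lambda_u$ has norm at most $e^{d(u)}$. So there is $r>0$ such that $|\lambda_u|\asymp e^{d(u)}$ and $|\arg\lambda_u|<\pi/4$ on the complex $r$--neighbourhood of $C_\sigma$, for all admissible $u$. There (3) holds, because $\bigwedge^2u^{-1}$ has norm $e^{d(u)}$ and
\[
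\widehat{u^{-1}x}\wedge\widehat{u^{-1}x'}=\frac{u^{-1}\hat x\wedge u^{-1}\hat x'}{\lambda_u(x)\lambda_u(x')}.
\]
Choose $m$ so that elements of length $m$ contract by a factor less than $1/2$, and choose $r/2=r_0<\dots<r_{m-1}<r$. Let $\Omega_\sigma$ be the union, over $|v|<m$ and $\sigma'v=\sigma$, of the images under $v^{-1}$ of the open $r_{|v|}$--neighbourhoods of $C_{\sigma'}$. Then (1) holds for generators, hence in general. On each piece $\lambda_u(v^{-1}x)=\lambda_{vu}(x)/\lambda_v(x)$. This gives (2), and (3) follows as before.
\end{proof}

\subsection{The determinant formula}
Fix $j\ge0$, $k\ge1$ and $p\ge0$. Consider families $f(J;\sigma_1,\dots,\sigma_k)$, indexed by spherical $J$ and alternating in the states $\sigma_i$. Each member is a square--integrable holomorphic $p$--form on $\Omega_{\sigma_1}\cup\dots\cup\Omega_{\sigma_k}$ with values in $E_J^j$. On this Hilbert space a ribbon acts by
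\[
(R_{J,u}f)(J;\sigma_1,\dots,\sigma_k)=e^{-z\tau_u}\,T_{J,u}\,(u^{-1})^*f(J^u;\sigma_1u,\dots,\sigma_ku).
\]
The value is $0$ if $u$ is not admissible at some $\sigma_i$, and the components indexed by sets other than $J$ are $0$. Thus $R_{J,u}R_{J^u,v}$ equals $R_{J,uv}$ when lengths add, and vanishes otherwise. Define
\[
\cD_z(j,k,p)=\sum_{J\subseteq K\text{ spherical}}(-1)^{|K\setminus J|}R_{J,u(J,K)}.
\]
The terms with $K=J$ add up to the identity.

We use two standard facts on weighted composition operators, for holomorphic maps with relatively compact image between bounded open sets of $\C^n$. Their singular values on Bergman spaces are $O(\|\text{weight}\|_\infty e^{-ci^{1/n}})$, $i\ge1$ \cite{BJ}. For a self--map $\phi$ of a connected domain and a weight $a$, there is a unique fixed point $\xi$, and the trace on $p$--forms is $a(\xi)\tr\bigwedge^p\phi'(\xi)/\det(1-\phi'(\xi))$ \cite{Ru}. By the first fact, $\det\cD_z(j,k,p)$ is entire and bounded by $\exp(C(1+|z|)^{n+1})$.

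\begin{thm}[Determinant formula]\label{det}
As a finite product,
\[
\zeta_M(z)=\prod_{j\ge0,\ k\ge1,\ p\ge0}\det\cD_z(j,k,p)^{(-1)^{j+k+p}}.
\]
\end{thm}
\begin{proof}
Write $\cD_z=1-\mathcal L$. The trace of $\mathcal L^m$ is a sum over closed words of $m$ moves. Fix one, with product $g$, and let $A$ be the matrix of the partial map that it induces on states. This map has a cycle exactly when the word is straight. Hence
\[
\sum_{k\ge1}(-1)^{k-1}\tr\textstyle\bigwedge^kA=1-\det(1-A)
\]
equals $1$ for straight words. For other words $A$ is nilpotent, and every term is $0$.

Suppose that the word permutes a set of $k$ states. By Lemma~\ref{domains}, the iterates of $g^{-1}$ shrink the union of their domains to the repelling endpoint $\xi$ of the axis of $g$. So exactly one component is mapped into itself. Since $\tau_g(\xi)=\ell(g)$, the alternating sum over $p$ of the traces on forms is $e^{-z\ell(g)}$. The alternating sum over $j$ gives $\str T_{J,g}$.

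Each trace $\tr\mathcal L^m$ is $O(C^me^{-cm\re z})$ for $\re z>0$. So $-\log\det\cD_z=\sum_m\tr\mathcal L^m/m$ for large $\re z$, and Proposition~\ref{words} gives the formula.
\end{proof}

\section{The Zero--Free Strip and Proof of the Main Theorem}\label{s4}
We now locate the zeros of the determinants. Most of them are handled by absolute convergence. One scalar determinant, which does not depend on $\Gamma$, needs an oscillation estimate.

Put $S_m=\sum_{|u|=m}R_{J,u}$, summed over ribbons. Lemma~\ref{descent} gives $\cD_z\sum_mS_m=1$, degree by degree in word length. Since $\cD_z-1$ is of trace class,
\begin{equation}\label{crit}
\sum_m\|S_m\|<\infty\quad\Longrightarrow\quad\det\cD_z\ne0.
\end{equation}
Lemma~\ref{domains} also gives, for $u\ne1$,
\begin{equation}\label{norm}
\|R_{J,u}\|\le C_z\|T_u\|\,e^{-(\re z+p)d(u)},\qquad\|T_u\|\le q_u.
\end{equation}

\subsection{Growth of word graphs}
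A \emph{word graph} is a finite directed graph with edges labelled by $S$, in which paths spell normal words and different paths from one vertex spell different words. We write a path and its element of $W$ with the same letter.

For a strongly connected component $\cC$ with at least one edge, let $h_\cC\le h$ be the abscissa of convergence of $\sum q_ue^{-zd(u)}$ over its paths. Call $\cC$ \emph{maximal} if $h_\cC=h$. By \eqref{morse}, the abscissa for the whole graph is the largest $h_\cC$. For a vertex $i$ of $\cC$, let $\Lambda_i\subseteq\partial\HH^n$ be the set of accumulation points of $v^{-1}o$, where $v$ runs over the paths in $\cC$ ending at $i$.

\begin{lemma}\label{full}
If $\cC$ is maximal, every $\Lambda_i$ has nonempty interior in $\partial\HH^n$, and every $s\in S$ labels an edge of $\cC$.
\end{lemma}
\begin{proof}
Let $a_m=\sum q_ue^{-hd(u)}$ over the paths of length $m$ in $\cC$. By \eqref{morse}, $a_{m+m'}\le Ca_ma_{m'}$. If some $a_m$ were less than $1/(2C)$, the sequence would decay exponentially and $\cC$ would not be maximal. So $a_m\ge c$ for all $m$.

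Regard $P$ as a chamber of $X$, and let $\nu$ be the Patterson--Sullivan measure on $\partial X$ based at $o$. We use two facts from \cite[Chapter~1]{Ro}. For large $r$, the shadow of a ball $B(x,r)$ has measure at least $ce^{-hd(o,x)}$. The Bowen--Margulis measure of $M$ is ergodic with full support, so the ray to $\nu$--almost every point accumulates on the whole phase space of the geodesic flow.

Consider the chambers whose Weyl distance from $P$ is spelled by a path of length $m$ in $\cC$. Their shadows have bounded overlap by the Morse lemma, so their union has measure at least $ca_m$. Hence a set of positive measure lies in these unions for infinitely many $m$. Choose in it the endpoint of a dense ray, and retract onto $\HH^n$ from $P$. We obtain a ray that is dense in $W\backslash T^1\HH^n$ and stays at bounded distance from an infinite path of $\cC$.

By compactness, every line in $\HH^n$ is at bounded distance from a $W$--translate of a bi--infinite path of $\cC$. So the sets $w\Lambda_j$ cover $\partial\HH^n$. By Baire's theorem some $\Lambda_j$ has interior, and each $\Lambda_i$ contains a translate of $\Lambda_j$.

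If $s$ did not occur, $\Lambda_i$ would lie in the limit set of $W_{S\setminus\{s\}}$. That set lies on one side of $H_s$. A limit set other than the whole sphere is nowhere dense, so this is impossible.
\end{proof}

Fix a deterministic automaton for normal words, with initial state $\beta_0$ and with all states accessible and accepting. Call $u$ \emph{wall--bound} if there is a wall $H$ such that $v^{-1}H$ is small for every prefix $v$ of the normal word of $u$.

\begin{lemma}\label{bound}
The series $\sum q_ue^{-zd(u)}$ over wall--bound $u$ has abscissa $h_1<h$. If $R_{J,u}\ne0$ and either $J\ne\emptyset$ or $k\ge2$, then $u$ is wall--bound.
\end{lemma}
\begin{proof}
Form the word graph with vertices $(\beta,H)$, where $H$ is small. An edge labelled $s$ leads to $(\beta s,sH)$ whenever this is a vertex. Every wall--bound element is spelled by a path. At a vertex $(\beta,H)$ we have $\Lambda_i\subseteq\partial H$, so no component is maximal.

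If $s\in J$, then $P$ and $uP$ both have a facet on $H_s$. A wall separating $vP$ from $H_s$ would be crossed twice by the minimal gallery from $P$ to $uP$ through $vP$. So $H=H_s$ works.

If $k\ge2$, two distinct states remain distinct after reading $u$. By \eqref{trans}, a wall in their final symmetric difference comes from a small wall in the symmetric difference at every earlier step.
\end{proof}

\paragraph{The main graph}
Let $\mathcal G$ be the word graph with vertices $(\sigma,\beta)$, and an edge labelled $s$ to $(\sigma s,\beta s)$ whenever both are defined. On families of holomorphic functions $F(\sigma,\beta)\in L^2(\Omega_\sigma)$ put
\[
(\cM_zF)(\sigma,\beta)(x)=\sum_sq_se^{-z\tau_s(x)}F(\sigma s,\beta s)(sx).
\]
This compact operator is block triangular with respect to the components of $\mathcal G$.

Fix a maximal component $\cC$. Let $\Sigma_i$ be the space of left--infinite paths in $\cC$ ending at $i$, and let $\Sigma=\bigsqcup_i\Sigma_i$. By Lemma~\ref{domains} there are surjections $\varpi:\Sigma_i\to\Lambda_i\subseteq C_\sigma$ with $\varpi(xu)=u^{-1}\varpi(x)$. We write $\tau_u(x)$ for $\tau_u(\varpi x)$.

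A \emph{cylinder} is a set $Z=\Sigma_jv$, with $v$ a path from $j$. Its diameter means that of $\varpi(Z)=v^{-1}\Lambda_j$, and is $\asymp e^{-d(v)}$. For $x,y\in\Sigma_i$, let $D(x,y)$ be the diameter of the smallest cylinder containing both. For $|u|=N$,
\[
D(xu,yu)\le\theta D(x,y),\qquad\theta=\theta(N)\to0\text{ as }N\to\infty.
\]

Maximality means that the potential $\log q_s-h\tau_s$ has pressure zero. The Ruelle--Perron--Frobenius theorem \cite[Chapter~2]{PP} gives a positive eigenfunction $\psi$ with eigenvalue $1$. It is Lipschitz for $D$, being a limit of averages of iterates of the constant function. Put
\[
p_u(x)=q_ue^{-h\tau_u(x)}\frac{\psi(xu)}{\psi(x)},\qquad(\cP G)(x)=\sum_{|u|=N}p_u(x)G(xu).
\]
Then $\cP1=1$, and $\cP$ preserves a probability measure $\omega$ of full support. A cylinder has $\omega$--measure comparable to that of its parent. The functions $\tau_u$ and $\log p_u$ are Lipschitz for $D$, with a constant $C_0$ independent of $u$.

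\begin{lemma}\label{expand}
The series $\sum_u\|T_u|_{E^\circ}\|e^{-zd(u)}$ converges for $\re z>h-c\,\varepsilon(M)$, where $c>0$ depends only on $P$ and $(q_s)$.
\end{lemma}
\begin{proof}
Put $\kappa(u)=\|T_u|_{E^\circ}\|/q_u\le1$. It is submultiplicative along paths. So it suffices to treat the paths of one maximal component of $\mathcal G$. By Lemma~\ref{full}, there is $N$ such that each vertex starts a path $u$ of length $N$ containing all generators.

Since $q_s\ge2$, for every $f\in E$ we have
\[
\|q_s^{-1}T_sf\|^2\le\|f\|^2-\tfrac34\|f-e_sf\|^2,\qquad\|q_s^{-1}T_sf-f\|\le2\|f-e_sf\|.
\]
Apply the letters of $u$ in turn to a unit vector $f\in E^\circ$, and let $\Xi$ be the total loss of squared norm. All intermediate vectors lie within $C\sqrt\Xi$ of $f$. Hence $\|f-e_sf\|\le C\sqrt\Xi$ for every $s$, and $\Xi\ge c\,\varepsilon(M)$.

It follows that $\sum_{|u|=N}p_u(x)\kappa(u)\le1-c\,\varepsilon(M)$ for all $x$. By iteration, the sum over $|u|=mN$ is at most $(1-c\,\varepsilon(M))^m$. Since $p_u\asymp q_ue^{-hd(u)}$ and $d(u)\le C|u|$, the lemma follows.
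\end{proof}

\subsection{The oscillation estimate}
We keep the maximal component $\cC$ and the notation above.

\begin{lemma}\label{osc}
There is $c_1>0$ with the following property. For every large $N$ and every vertex $i$ there are paths $u_1,u_2$ of length $N$ from $i$ such that $\tau_{u_1}-\tau_{u_2}$ has oscillation at least $c_1\diam Z$ on every cylinder $Z\subseteq\Sigma_i$.
\end{lemma}
\begin{proof}
There are two infinite paths from $i$ with distinct endpoints $\eta_1,\eta_2$. Otherwise all loops at $i$ would share an attracting fixed point, hence an axis, and $\Lambda_i$ would be a point. Let $u_1,u_2$ be their prefixes of length $N$.

On the sphere, $\lambda_{u_a}(\xi)/\cosh d(u_a)$ tends to $|\xi-\eta_a|^2/2$ for $a=1,2$. So $\eta_a\notin\Lambda_i$, by Lemma~\ref{domains}(2). Up to a constant, $\tau_{u_1}-\tau_{u_2}$ therefore converges in $C^1$ near $\Lambda_i$ to $2\log(|\xi-\eta_1|/|\xi-\eta_2|)$. In a suitable conformal chart this is $2\log|x|$ plus a constant, so it has no critical point. Thus the gradient of $\tau_{u_1}-\tau_{u_2}$ is bounded below on $\Lambda_i$, uniformly in large $N$.

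Let $Z=\Sigma_jv$ and $\xi_0\in\Lambda_j$. The function $G(\xi)=(\tau_{u_1}-\tau_{u_2})(v^{-1}\xi)$ has gradient of size at least $ce^{-d(v)}$ at $\xi_0$, since $v^{-1}$ is conformal. Moreover
\[
e^{G(\xi)-G(\xi_0)}=\frac{l_1(\xi)}{l_2(\xi)},\qquad l_a=\frac{\lambda_{vu_a}}{\lambda_{vu_a}(\xi_0)}.
\]
The $l_a$ are affine functions, are $\asymp1$ on $\Lambda_j$, and equal $1$ at $\xi_0$. Hence $\|l_1-l_2\|\ge ce^{-d(v)}$. By Lemma~\ref{full}, $\Lambda_j$ lies in no affine hyperplane. So $|l_1-l_2|\ge ce^{-d(v)}$ at some point of $\Lambda_j$, as required.
\end{proof}

\begin{prop}\label{dolg}
For each $b_0>0$ there is $\delta>0$ such that the block of $\cM_z$ at $\cC$ has spectral radius less than $1$ whenever $h-\delta\le\re z\le h$ and $|\im z|\ge b_0$.
\end{prop}
\begin{proof}
We may take $\delta<1$ and $b=\im z\ge b_0$. Suppose that $F\ne0$ is an eigenfunction with eigenvalue $|\lambda|\ge1$.

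\textbf{Step 1: Set--up.} If $F$ vanished on all $\Lambda_i$, Lemma~\ref{domains}(3) would give
\[
|F|\le C_z\sum_{|u|=m}q_ue^{-(\re z+1)d(u)}\longrightarrow0\qquad(m\to\infty).
\]
So $f=(F\circ\varpi)/\psi$ is a nonzero Lipschitz function on $\Sigma$. It satisfies
\begin{equation}\label{eig}
\lambda^Nf(x)=\sum_{|u|=N}a_u(x)f(xu),\qquad a_u=p_ue^{(h-z)\tau_u}.
\end{equation}
With $\kappa=e^{C\delta N}$ we have $|a_u|\le\kappa p_u$. There is also $C_1$, independent of $N$ and $z$, such that for $x,y\in\Sigma_i$
\[
|a_u(y)|\le C_1\kappa p_u(x),\qquad|a_u(x)-a_u(y)|\le C_1(1+b)\kappa p_u(x)D(x,y).
\]
Put $A=4(C_0+C_1)(1+1/b_0)$. A \emph{majorant} is a function $U>0$ such that, for all $i$ and $x,y\in\Sigma_i$,
\[
|f(x)|\le U(x),\qquad|f(x)-f(y)|\le AbD(x,y)U(x),\qquad U(x)\le e^{AbD(x,y)}U(y).
\]
Large constants are majorants. From any majorant we shall construct another whose $L^2(\omega)$ norm is smaller by a fixed factor. This forces $f=0$, a contradiction.

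Choose $\rho>0$ so small that $2C_0\rho\le1$, that $\rho/b_0<\diam\Lambda_i$ for all $i$, and that each $|a_u|$ varies by a factor at most $1.1$ on cylinders of diameter at most $\rho/b_0$. Partition $\Sigma$ into the maximal cylinders $\hat Z$ of diameter at most $\rho/b$. Their diameters are at least $c_0\rho/b$, for a fixed $c_0>0$. Put $\vartheta=c_0c_1\rho$, which we may assume is at most $1$. Choose $N$ so large that Lemma~\ref{osc} applies, $(1+C_1)\theta\le1/4$, and $64A\theta\rho\le\vartheta$.

\textbf{Step 2: Cancellation.} Fix a majorant $U$ and a cylinder $\hat Z$, and let $u_1,u_2$ be as in Lemma~\ref{osc}. Denote by $t_1,t_2$ the corresponding terms of \eqref{eig}. On $\hat Zu_a$ the function $\log U$ varies by at most $\vartheta/64$, and $f$ varies by at most $\vartheta U/64$.

If $|f|\le U/2$ somewhere on $\hat Zu_a$, for $a=1$ or $2$, then $|f|\le3U/4$ on all of $\hat Zu_a$. In this case put $Z=\hat Z$ and $u_Z=u_a$.

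Otherwise the arguments of $f(xu_1)$ and $f(xu_2)$ together vary by at most $\vartheta/8$ on $\hat Z$. The oscillation of $b(\tau_{u_1}-\tau_{u_2})$ on $\hat Z$ lies between $\vartheta$ and $1$. So at some point of $\hat Z$ the angle between $t_1$ and $t_2$ is at least $7\vartheta/16$. It remains at least $\vartheta/8$ on the largest cylinder $Z\subseteq\hat Z$ around that point with diameter at most $\vartheta/(16C_0b)$. The ratio $|t_1/t_2|$ varies by a factor at most $2$. After renumbering, $|t_1|\le2|t_2|$ on $Z$, and so
\[
|t_1+t_2|\le(1-\eta)|t_1|+|t_2|\quad\text{on }Z,\qquad\text{for }0<\eta\le\tfrac13\bigl(1-\cos\tfrac\vartheta8\bigr).
\]
In this case put $u_Z=u_1$.

Let $\chi=1-\eta$ on all the sets $Zu_Z$ and $\chi=1$ elsewhere. Put $U'=\kappa\,\cP(\chi U)$. In both cases \eqref{eig} gives $|f|\le U'$.

\textbf{Step 3: Regularity.} Every $Z$ has diameter at least $c\vartheta/b$. So for small $\eta$, independent of $b$, each function $x\mapsto\log\chi(xu)$ is Lipschitz with constant $Ab/4$. Then $\log U'$ is Lipschitz with constant $C_0+Ab\theta+Ab/4\le Ab$. Also, by \eqref{eig} and $\chi\ge1/2$,
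\[
|f(x)-f(y)|\le\kappa C_1(1+b+Ab\theta)D(x,y)\,\cP U(x)\le AbD(x,y)U'(x).
\]
Thus $U'$ is a majorant.

\textbf{Step 4: Decay.} By Cauchy--Schwarz, $U'^2\le\kappa^2\cP(\chi^2)\cP(U^2)$. On each $Z$ we have $\cP(\chi^2)\le1-\eta\min_{|u|=N,\,x}p_u(x)$. The function $\cP(U^2)$ varies by a bounded factor on $\hat Z$, and $\omega(Z)\ge c\,\omega(\hat Z)$. Therefore
\[
\int U'^2\,d\omega\le\kappa^2(1-\eta')\int\cP(U^2)\,d\omega=\kappa^2(1-\eta')\int U^2\,d\omega,
\]
with $\eta'>0$ independent of $b$ and $\delta$. It remains to choose $\delta$ so that $\kappa^2(1-\eta')<1$.
\end{proof}

\subsection{Summary: proof and refinement of the main theorem}
The operators $\cD_z$ preserve the summands $J=\emptyset$ and $J\ne\emptyset$. On the first of these, $j=0$ and the coefficients split as $E=\C\oplus E^\circ$. Let $\mathcal Z(z)$ be the determinant of $\cD_z(0,1,0)$ on the summand with $J=\emptyset$ and coefficients in $\C$. There $T_u$ acts by $q_u$, so $\mathcal Z$ depends only on $P$ and $(q_s)$.

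\begin{thm}[Main theorem, refined form]\label{refined}
There are $c,\delta_0>0$, depending only on $P$ and $(q_s)$, such that:
\begin{enumerate}
\item $\mathcal Z\zeta_M$ is holomorphic and nowhere zero for $\re z>h-c\,\varepsilon(M)$;
\item the only zero of $\mathcal Z$ with $\re z>h-\delta_0$ is a simple zero at $h$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), apply \eqref{crit} and \eqref{norm} to each remaining factor of Theorem~\ref{det}.
\begin{itemize}
\item If $p\ge1$, the factor has no zero for $\re z>h-1$.
\item If $J\ne\emptyset$ or $k\ge2$, it has no zero for $\re z>h_1$, by Lemma~\ref{bound}.
\item On the summand with coefficients in $E^\circ$, use Lemma~\ref{expand}.
\end{itemize}
Since $\varepsilon(M)\le|S|$, one constant $c$ serves in all three cases.

For (2), note that on the scalar summand $(S_mf)(\sigma)=(\cM_z^mF)(\sigma,\beta_0)$, where $F(\sigma,\beta)=f(\sigma)$. So $\mathcal Z(z)\ne0$ whenever $\cM_z$ has spectral radius less than $1$. The block at a component $\cC$ has this property for $\re z>h_\cC$, by absolute convergence. Together with Proposition~\ref{dolg}, this shows two things. The function $\mathcal Z$ has no zero with $\re z\ge h$, except possibly $h$. It has only finitely many zeros in some larger half--plane. Shrinking that half--plane gives $\delta_0$.

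The Dirichlet series $\log\zeta_M$ has positive coefficients and abscissa $h$. By Landau's theorem it is singular at $h$, so $\zeta_M$ has a pole there, of some order $m\ge1$. As there is no other pole on $\re z=h$, the lengths of closed geodesics do not lie in a discrete subgroup of $\R$. Roblin's theorem \cite[Chapter~5]{Ro} then gives $\pi_M(t)\sim e^{ht}/(ht)$. This forces $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) is Theorem~\ref{det}, and part (2) is Theorem~\ref{refined} after decreasing $c$. For (3), put $\delta=c\,\varepsilon(M)$; we may assume $\delta<h$. Apply the Borel--Carath\'eodory inequality to each determinant. It gives $\zeta_M'/\zeta_M=O(|z|^{n+1})$ for $\re z\ge h-\delta/2$, away from $h$.

The function $-\zeta_M'/\zeta_M$ is the Laplace--Stieltjes transform of the increasing function $\Psi(t)=\sum_{m\ell(\gamma)\le t}\ell(\gamma)$. Convolve $\Psi$ with a smooth bump of width $\eta$, invert the transform, and shift the contour to $\re z=h-\delta/2$. By monotonicity,
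\[
\Psi(t)=\frac{e^{ht}}h+O(\eta e^{ht})+O\bigl(\eta^{-n-1}e^{(h-\delta/2)t}\bigr).
\]
Take $\eta=e^{-\delta t/(2n+4)}$. The terms with $m\ge2$ contribute $O(te^{ht/2})$. Partial summation gives (3) with $c'=c/(2n+4)$.
\end{proof}

\section{Examples}\label{s5}
We make the wall factors explicit for polygons, and give a class of buildings in which the error exponent is the same for all quotients.

\subsection{Right--angled polygons}
Let $P$ be a right--angled polygon, so that $X$ is one of Bourdon's buildings \cite{Bo}. The small walls are the sides of $P$, and the states are the spherical subsets of $S$. On the summand $J=\emptyset$, $k=1$, the operator on $p$--forms is
\[
\cD_z^{(p)}=1-\sum_sR_{\emptyset,s}+\sum_{\{s,t\}\text{ adjacent}}R_{\emptyset,s}R_{\emptyset,t}.
\]
A straight word whose axis is not a wall has exactly one cyclic state, by the proof of Lemma~\ref{bound}. Let $a_s,b_s$ be the neighbours of $s$, and let $\ell_s$ be twice the length of the side $s$. The word $(a_sb_s)^k$ along $H_s$ fixes two states, namely $\{b_s\}$ and $\{b_s,s\}$. Comparing with Proposition~\ref{lines} gives
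\[
\zeta_M(z)=\frac{\det\cD_z^{(1)}}{\det\cD_z^{(0)}\det\cD_z^{(2)}}\prod_{s\in S}\frac{\det(1-e^{-z\ell_s}T_{a_s}T_{b_s}\mid E)^2}{\det(1-e^{-z\ell_s}T_{a_s}T_{b_s}\mid E_{\{s\}})}.
\]
The correction is built from Ihara--Hashimoto determinants.

\subsection{Simplices of large thickness}
Suppose that $P$ is a simplex and that $q=\min_sq_s\ge16n^2$. We use the angle method of \cite{DJ}. Rank two residues are generalized polygons. By their spectrum \cite{FH}, the cosine of the angle between $E_{\{s\}}$ and $E_{\{t\}}$, modulo their intersection, is at most $2/\sqrt q$. With $f_s=1-e_s$ this gives $f_sf_t+f_tf_s\ge-2q^{-1/2}(f_s+f_t)$. Summing over pairs,
\[
\Bigl(\sum_sf_s\Bigr)^2\ge\Bigl(1-\frac{2n}{\sqrt q}\Bigr)\sum_sf_s,\qquad\text{so}\qquad\varepsilon(M)\ge\frac12.
\]
Hence one zero--free strip, and one exponent in the prime geodesic theorem, serve for all compact quotients of all buildings with these parameters.

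\section*{Further Directions}
\addcontentsline{toc}{section}{Further Directions}

\paragraph{(1) Mixing}
Proposition~\ref{dolg} is the kind of estimate that yields exponential mixing for smooth flows. We expect the same conclusion for the Bowen--Margulis measure of $M$, but do not prove it here. We also give no explicit value for $\delta_0$.

\paragraph{(2) Cohomology and functional equations}
For graphs and for hyperbolic surfaces, the order of $\zeta_M$ at $z=0$ is topological. Theorem~\ref{det} shows that this order is defined for hyperbolic buildings. It remains to relate it to the cohomology of $M$, and to decide whether the involution $T_s\mapsto T_s^{-1}$ underlies a functional equation for the determinants.

\end{document}
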